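\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\In}{\mathsf{I}}
\newcommand{\Out}{\mathsf{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thm21}{Theorem 2.1}
\newtheorem*{thm22}{Theorem 2.2}
\newtheorem*{thm23}{Theorem 2.3}

\begin{document}
\title{Decay of Spin and Electron Correlations in the Hubbard Chain at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the equilibrium dynamics of the infinite one-dimensional
Hubbard model in zero magnetic field. For every interaction strength, positive
temperature and chemical potential, it proves that all eigenoperators of the
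time evolution are spin singlets. In particular, the local spin autocorrelation
and the one-electron Green's function tend to zero in time-averaged mean square.
At half filling the same is true of density and pair correlations. The proof
uses unitary circuits that move an impurity along the chain without changing
the energy. It does not rely on the Bethe ansatz or on a hydrodynamic hypothesis.
\end{abstract}


\section{Introduction}

\paragraph{Overview}

This paper asks whether a spin or an electron placed at one site of the Hubbard
chain, in thermal equilibrium, eventually leaves that site. In spectral terms the
question is whether the local spectral functions are free of atoms. It is an
instance of the problem of return to equilibrium \cite{Ro1973}.

For chains that map to free fermions such questions can be answered by explicit
computation \cite{Ro1973,ArBa1983}. For interacting chains, Doyon \cite{Do2022a}
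and Ampelogiannis and Doyon \cite{AmDo2023} proved that correlations average to
zero along almost every space-time ray $x=vt$. As they point out, this leaves the
ray $v=0$ undecided. That ray needs an argument specific to the model, since
the conclusion fails for decoupled sites.

The Hubbard chain is integrable \cite{LiWu1968,Sh1986}. Generalized hydrodynamics
and simulations predict that its spin spreads superdiffusively in zero field,
carried by very large bound states of magnons \cite{IlDeMePr2018,Fa2020}. There
are also lower bounds on diffusion constants \cite{Pr2014,Do2022b}. Such bounds
are compatible with a fixed fraction of each spin staying in place forever. We
know of no earlier proof that excludes this in the interacting Hubbard chain at
any temperature, and excluding it is the purpose of this paper.

The proof compares two consequences of integrability. The first is that some
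local densities overlap the total spin and yet have almost no time-invariant
part. The second is that a single time-invariant operator of spin one would give
every such density a substantial time-invariant part.

Several ingredients come from earlier work. The impurities we use are integrable
impurities in the sense of Andrei and Johannesson \cite{AnJo1984}, and their
defining identity is a version of Sutherland's equation \cite{Su1970}. They are
modeled on Shastry's Lax operator \cite{Sh1986} and on its bound-state and fused
versions \cite{Be2007,ArFr2008,BeLeNa2015}, although we verify the identities we
need directly. Obtaining currents by differentiating in the parameter of an
impurity is an idea found in \cite{Po2020}. Lemma~\ref{Complete} adapts to a
correlated thermal input the link between asymptotic completeness and state
preparation in \cite{KuMa2000,GoHaKu2017}. The use of a large spin reflects the
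role of large bound states in \cite{IlDeMePr2018,Fa2020}.

\paragraph{Organization of the Paper}

The results are stated in \S\ref{MainResults}. \S\ref{Preliminaries} collects
the facts on Gibbs states and on impurities that the proofs use.
\S\ref{Analysis} constructs the mobile densities (Theorem~\ref{Mobile}), shows
that an invariant spin would trap them (Theorem~\ref{Trapping}), and deduces the
decay of correlations (Theorem~\ref{Decay}). \S\ref{Validation} contains
consistency checks. The impurities are constructed in the Appendix.

\paragraph{Limitations}

The paper does not prove full ergodicity of the Hubbard chain. Singlet
observables, such as the energy density, are not covered, and neither is the
particle density away from half filling. Decay is obtained in time-averaged mean
square and without a rate. Ground states are not treated, and the proof uses the
spin-rotation invariance of the state.


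\section{Main Results} \label{MainResults}

\paragraph{Hubbard Chain}

Let $\fA$ be the $C^*$-algebra generated by fermion operators
$c_{x\uparrow},c_{x\downarrow}$, $x\in\mathbb{Z}$. Let $\alpha_t$ be the time
evolution generated by
\[
H=-\sum_{x}\sum_{\varsigma=\uparrow,\downarrow}
\left(c_{x\varsigma}^*c_{x+1,\varsigma}+c_{x+1,\varsigma}^*c_{x\varsigma}\right)
+U\sum_x\left(n_{x\uparrow}-\tfrac12\right)\left(n_{x\downarrow}-\tfrac12\right),
\]
and let $\tau$ be translation by one site. Throughout we fix
\[
U\neq0,\qquad 0\le\beta<\infty,\qquad \mu\in\mathbb{R}.
\]
The equilibrium state $\omega$ is the thermodynamic limit of the states
proportional to $\exp(-\beta H+\mu N)$, where $N$ is the particle number.
Half filling is $\mu=0$.

The spin operators $S^1_x,S^2_x,S^3_x$ generate an action of $SU(2)$ that
preserves $H$ and $\omega$. We abbreviate $S_x=S_x^3$. The substitution
$c_{x\downarrow}\mapsto(-1)^xc_{x\downarrow}^*$ reverses the sign of $U$ and turns
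the spin into the {\em pseudospin} $\eta^a_x$, with
$\eta_x^3=(n_{x\uparrow}+n_{x\downarrow}-1)/2$. Pseudospin rotations preserve $H$
\cite{YaZh1990}, and they preserve $\omega$ when $\mu=0$.

Let $\fM$ be the von Neumann algebra generated by $\fA$ in the GNS representation
of $\omega$. We regard operators as vectors in the GNS space, with
\[
\langle A,B\rangle=\omega(A^*B),\qquad \|A\|_2=\omega(A^*A)^{1/2}.
\]
The operator norm is $\|A\|$. Let $P$ be the orthogonal projection onto the
time-invariant vectors.

An operator is {\em neutral} if it is fixed by the gauge group $U(1)$ generated by
$N$. A {\em spin vector} is a triple of neutral operators that transforms like
$(S^1_x,S^2_x,S^3_x)$. Let $\mathcal{D}$ be the set of third components of local
spin vectors. For $D\in\mathcal{D}$ put
\[
D(R)=\sum_{x=1}^R\tau^xD,\qquad
\chi(D)=\sum_{x\in\mathbb{Z}}\langle\tau^xD,S_0\rangle .
\]
The number $\chi(D)$ is the overlap of $D$ with the total spin.

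\paragraph{Properties of the Dynamics}

The first result gives densities that carry spin and have almost no invariant part.

\begin{theorem}[Mobile Densities] \label{Mobile}
There exist $\chi_*\ne0$ and $D_1,D_2,\ldots\in\mathcal{D}$ such that, as $d\to\infty$,
\[
\chi(D_d)\to\chi_*,\qquad \sup_{R\ge1}R^{-1/2}\|PD_d(R)\|_2\to0 .
\]
\end{theorem}

The second result says that one invariant spin would rule out such densities.

\begin{theorem}[Trapping] \label{Trapping}
Suppose that $\fM$ contains a nonzero time-invariant spin vector. Then there
exists $C$ such that, for all $D\in\mathcal{D}$,
\[
|\chi(D)|\le C\sup_{R\ge1}R^{-1/2}\|PD(R)\|_2 .
\]
\end{theorem}

Together these show that there is no such spin vector. This leads to the main result.

\begin{theorem}[Decay of Correlations] \label{Decay}
Let $A\in\fA$ have zero average over spin rotations. Then the spectral measure of
$A$ under the time evolution has no atoms, and for all $B\in\fA$,
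\begin{equation} \label{MeanSquare}
\lim_{T\to\infty}\frac1T\int_0^T\left|\omega\big(B\,\alpha_t(A)\big)\right|^2dt=0 .
\end{equation}
If $\mu=0$, the same holds for every $A$ with zero average over pseudospin rotations.
\end{theorem}

\paragraph{Implications}

Taking $A=S_x$ or $A=c_{x\varsigma}$ shows that the spin correlation function and
the Green's function decay at fixed positions, for all $\beta$ and $\mu$. At half
filling one can also take $A=n_{x\uparrow}+n_{x\downarrow}-1$ or
$A=c_{x\uparrow}c_{x\downarrow}$.

The theorem also covers local perturbations of arbitrary strength. If $B$ is local,
the KMS condition gives $\omega(B^*\alpha_t(A)B)=\omega(B'\alpha_t(A))$ for some
$B'\in\fA$. So a finite region that is initially polarized loses its magnetization
in the sense of \eqref{MeanSquare}.


\section{Preliminaries} \label{Preliminaries}

The Jordan--Wigner transformation identifies the even part of $\fA$ with the even
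part of a spin chain with one factor $\C^4$ per site. The Hamiltonian remains
nearest-neighbor. Theorems~\ref{Mobile} and \ref{Trapping} concern only neutral,
hence even, operators. Until \S\ref{DecayProof} we therefore let $\fA$ denote the
algebra of this spin chain.

\begin{definition}
A {\em movable impurity} consists of a finite-dimensional unitary representation
$\V$ of $SU(2)\times U(1)$, an invariant unitary $L$ on $\V\otimes\C^4$, and an
invariant self-adjoint operator $h$ on $\C^4\otimes\V\otimes\C^4$, such that
\begin{equation} \label{Move}
L_xH^{(x-1)}L_x^*=H^{(x)} .
\end{equation}
Here $L_x$ acts on $\V$ and site $x$, and $H^{(x)}$ is $H$ with the hopping term
between $x$ and $x+1$ replaced by $h$.

The impurity is {\em absorbing} if there are unit vectors $e\in\C^4$ and
$e_*\in\V$ such that $e_*\otimes e$ is an eigenvector of $L$ and, for all $w\in\V$,
\[
\lim_{\ell\to\infty}\big(1-|e_*\rangle\langle e_*|\big)\,
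\mathsf{L}\,(w\otimes e^{\otimes\ell})=0
\]
in norm, both for $\mathsf{L}=L_\ell\cdots L_1$ and for its adjoint.
\end{definition}

All but finitely many terms cancel in \eqref{Move}, so it is an identity between
matrices. We write $s$ for the third component of the spin of $\V$.

For a unit vector $\nu\in\mathbb{R}^3$, let $\rho_\nu$ be the spin rotation of $\fA$
by $\pi/2$ about $\nu$. If $A$ is local, then $\rho_\nu(A)$ is a polynomial in $\nu$.
The following proposition is proved in the Appendix.

\begin{proposition}[Three Families of Impurities] \label{Families}
Let $\Gamma'$ be the fermion parity of the second factor of $\C^4\otimes\C^4$, with
eigenspaces $\V_\pm$. The second factor has spin $0$ on $\V_+$ and spin $\frac12$
on $\V_-$.
\begin{description}
\item[I1)] For $0\le\varphi<\pi$ there is a movable impurity
$(L_\varphi,h_\varphi)$ on $\C^4\otimes\C^4$ that commutes with $\Gamma'$ and is
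real-analytic in $\varphi$. For $\varphi>0$ its restrictions to $\V_\pm$ are
absorbing. The operator $h_0$ does not act on the second factor.

\item[I2)] For $j=1,2$ there is a family of movable impurities on
$\C^4\otimes\C^4$, real-analytic in $(\varphi,p)$ near $(\pi/2,0)$ and absorbing for
$p\ne0$. At $p=0$, $L$ equals $L_\varphi$ times a function of $\Gamma'$, and
$h=h_\varphi+E_j(\varphi)\Gamma'$. The function $E_1-E_2$ is not constant.

\item[I3)] For $n\ge2$ there is a movable impurity on $\C^4\otimes\C^n$, where $\C^n$
is a neutral irreducible representation of $SU(2)$ with generators $\frac n2\hat\nu^a$.
It satisfies $\|h\|\le C$ and $\|[L,\hat\nu^a]\|\le C/n$. If $A$ is neutral and
supported in $[a,b]$, and $\rho_\nu(\tau A)=\sum_iq_i(\nu)A_i$ with polynomials
$q_i$, then
\[
\Big\|L_{b+1}\cdots L_a\,A\,(L_{b+1}\cdots L_a)^*-\sum_iq_i(\hat\nu)A_i\Big\|\le C_A/n .
\]
\end{description}
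\end{proposition}

The order of factors in $q_i(\hat\nu)$ does not matter here, because
$[\hat\nu^a,\hat\nu^b]=O(1/n)$ and $\sum_a(\hat\nu^a)^2=1-n^{-2}$.

We use two published facts about Gibbs states in one dimension. Below $C$ and
$\lambda$ denote positive constants that may change from line to line.

\begin{description}
\item[G1)] Let $G$ be a nearest-neighbor Hamiltonian with uniformly bounded terms.
It has a unique KMS state at unit temperature, which is the limit of the
finite-volume Gibbs states \cite{Ar1975}. Local observables are entire analytic
for its dynamics. If $\Phi$ acts on at most three adjacent factors and $|t|\le1$,
then $e^{-tG}\Phi e^{tG}$ has norm at most $C\|\Phi\|$, and it lies within
$Ce^{-d}\|\Phi\|$ of an operator supported within distance $d$ of $\Phi$. The
constant depends only on the bound on the terms, and not on the dimensions of the
factors \cite{Ar1969,PePe2023}.

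\item[G2)] For a translation-invariant chain,
$|\omega(XY)-\omega(X)\omega(Y)|\le Ce^{-\lambda d}\|X\|\|Y\|$ whenever $X$ and $Y$
are supported in opposite half-lines at distance $d$ \cite{Ar1969}.
\end{description}

We apply these to $G=\beta H-\mu N$, with or without an impurity. We also use
standard properties of KMS states \cite{BrRo1997}. The GNS vector is separating.
Right multiplication by an entire analytic element is bounded for $\|\cdot\|_2$.
If $F$ is fixed by the modular group, then $\|XF\|_2\le\|F\|\|X\|_2$.

\begin{lemma} \label{Cut}
Let $\omega$ be the equilibrium state of the chain with or without an impurity.
\begin{description}
\item[(a)] If $\omega_0$ is the product state obtained by deleting one hopping
term, or by deleting $h$, then $C^{-1}\omega_0\le\omega\le C\omega_0$.
\item[(b)] Suppose that $X$ and the impurity lie on one side of an ordinary bond,
and that $Y$ lies on the other side at distance at least $d$ from that bond. Then
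\[
|\omega(X^*Y)-\omega(X^*)\omega(Y)|\le Ce^{-\lambda d}\|X\|_2\|Y\| .
\]
\item[(c)] If $h$ depends real-analytically on parameters, then so do $\omega(X)$,
for $X$ local, and $\sum_y\omega(sS_y)$.
\end{description}
For the impurities {\bf I3}, the constants in {\bf (a)} and {\bf (b)} do not depend on $n$.
\end{lemma}

\begin{proof}
Write $G=G_0+\Phi$, where $\Phi$ is the deleted term, and put
$\Phi(t)=e^{-tG_0}\Phi e^{tG_0}$. Then
\begin{equation} \label{Dyson}
\omega(X)=\frac{\omega_0(X\Theta)}{\omega_0(\Theta)},\qquad
\Theta=\sum_{k\ge0}(-1)^k\int_{0<t_1<\cdots<t_k<1}\Phi(t_1)\cdots\Phi(t_k)\,dt ,
\end{equation}
and $\omega_0(\Theta)\ge e^{-\|\Phi\|}$. By {\bf G1}, $\Theta$ is bounded and
exponentially localized near $\Phi$. The same series bounds $e^{-G/2}e^{G_0/2}$ and
its inverse uniformly in the volume, which gives {\bf (a)}.

Apply \eqref{Dyson} to the pure chain with the roles of $\omega$ and $\omega_0$
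exchanged. This shows that the estimate {\bf G2} also holds in the Gibbs state of
a half-line, when $X$ is within distance $d/2$ of the endpoint and $Y$ is at
distance at least $d$ from it.

For {\bf (b)}, delete the given bond, so that $\omega_0=\omega_1\otimes\omega_2$,
where $\omega_2$ is a half-line Gibbs state. Write $\Phi$ as a finite sum of
products across the bond. The $k$th term of $\omega_0(X^*Y\Theta)$ is then an
integral over the simplex of at most $C^k$ products
$\omega_1(X^*Z_1)\omega_2(YZ_2)$. The first factor is at most
$C^k\omega_0(X^*X)^{1/2}$. The second differs from $\omega_2(Y)\omega_2(Z_2)$ by
at most $C^ke^{-\lambda d}\|Y\|$. Summing over $k$ and using {\bf (a)} gives
\[
|\omega(X^*Y)-\omega(X^*)\omega_2(Y)|\le Ce^{-\lambda d}\|X\|_2\|Y\| .
\]
The case $X=1$ allows us to replace $\omega_2(Y)$ by $\omega(Y)$.

For {\bf (c)}, take $\Phi=\beta h$. The series $\Theta$ is entire in $h$. Since
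$\omega_0(S_y)=0$, the numbers $\omega_0(sS_y\Theta)$ decay exponentially in $|y|$,
uniformly for $h$ in bounded complex sets.
\end{proof}


\section{Analysis of the Dynamics} \label{Analysis}

\subsection{Scattering by an Impurity}

Fix a movable impurity. Equip $\fB=B(\V)\otimes\fA$ with the dynamics of $H^{(0)}$
and with its equilibrium state, again denoted by $\omega$. Define unitaries by
$V_0=1$ and $V_x=L_xV_{x-1}$ for $x\in\mathbb{Z}$, and put $X^{[x]}=V_x^*XV_x$.
We refer to $V_xXV_x^*$ as the operator $X$ {\em in frame $x$}. By \eqref{Move},
the Hamiltonian in frame $x$ is $H^{(x)}$, so Lemma~\ref{Cut} holds in every frame
with the same constants.

For $A\in\fA$ define the incoming and outgoing copies
\[
\In(A)=\lim_{x\to-\infty}A^{[x]},\qquad \Out(A)=\lim_{x\to+\infty}A^{[x]} .
\]
If $A$ is supported in $[a,b]$, then $\In(A)=A^{[x]}$ for all $x<a$, and
$\Out(A)=A^{[x]}$ for all $x\ge b$.

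Both maps are $*$-homomorphisms that commute with $SU(2)\times U(1)$. They also
intertwine the time evolutions, because the evolution of $A$ under $H^{(x)}$
converges to $\alpha_t(A)$ as $|x|\to\infty$. They therefore pull the KMS state of
$\fB$ back to the unique KMS state of $\fA$. So $\In$ and $\Out$ extend to
isometries of the GNS spaces and to normal embeddings of $\fM$. The contraction
\[
\mathcal{T}=\Out^*\In
\]
commutes with the time evolution of the pure chain.

The automorphism $\sigma(X)=(\tau X)^{[1]}$ of $\fB$, where $\tau$ acts trivially on
$\V$, commutes with the dynamics and preserves $\omega$. It satisfies
$\sigma\In=\In\tau$, $\sigma\Out=\Out\tau$ and $\sigma^x(s)=s^{[x]}$. Since $L_x$
commutes with $s+S_x$,
\begin{equation} \label{SpinBalance}
\In(S_x)-\Out(S_x)=s^{[x]}-s^{[x-1]} .
\end{equation}

The next lemma shows that an absorbing impurity is determined by the sites it has
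recently crossed.

\begin{lemma} \label{Complete}
Suppose that the impurity is absorbing. For $d\ge1$ there is a linear,
$SU(2)\times U(1)$-covariant map $Y\mapsto Y_d$ from $B(\V)$ to the observables
supported in $(-d,0]$, such that
\[
\|Y_d\|\le\|Y\|,\qquad \|Y-\In(Y_d)\|_2\le Ce^{-\lambda d}\|Y\| .
\]
Moreover, $\In$ is unitary, and for every $X\in\fB$ the vectors $\sigma^x(X)$
converge weakly to $\omega(X)1$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
In frame $-d$, the operator $Y$ acts on $\V$ and the sites in $(-d,0]$. Let $Y_d$ be
its normalized partial trace over $\V$. By Lemma~\ref{Cut}(a) this partial trace is
bounded for $\|\cdot\|_2$, uniformly in $d$. Hence
\begin{equation} \label{BestApprox}
\|Y-\In(Y_d)\|_2\le C\|Y-\In(A)\|_2\quad\text{for every $A$ supported in $(-d,\infty)$.}
\end{equation}

We first show that $Y\in\In(\fM)$. Let $\mathsf{L}_1$ and $\mathsf{L}_2$ move the
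impurity across two consecutive blocks of $\ell$ sites, and write $e^\ell$ for
$e^{\otimes\ell}$. By absorption there are contractions $J,J'$ and numbers
$\varepsilon_\ell\to0$ such that, for unit vectors $w$,
\[
\|\mathsf{L}_i(w\otimes e^\ell)-e_*\otimes Jw\|\le\varepsilon_\ell,\qquad
\|\mathsf{L}_i^*(w\otimes e^\ell)-e_*\otimes J'w\|\le\varepsilon_\ell .
\]
Apply in turn $\mathsf{L}_2\mathsf{L}_1$, $Y$, $\mathsf{L}_2^*$ and $\mathsf{L}_1^*$.
Up to a fixed phase and an error $3\varepsilon_\ell\|Y\|$, this gives
\begin{align*}
w\otimes e^\ell\otimes e^\ell&\mapsto e_*\otimes Jw\otimes e^\ell
\mapsto Ye_*\otimes Jw\otimes e^\ell\\
&\mapsto e_*\otimes Jw\otimes J'Ye_*\mapsto w\otimes e^\ell\otimes J'Ye_* .
\end{align*}
Let $\Pi$ project the two blocks onto $e^\ell\otimes e^\ell$. We have found an operator
$Y'$, acting on the sites only, with
\begin{equation} \label{Reset}
\big\|\big((\mathsf{L}_2\mathsf{L}_1)^*Y\mathsf{L}_2\mathsf{L}_1-Y'\big)\Pi\big\|
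\le3\varepsilon_\ell\|Y\| .
\end{equation}

Let $Y^i$ run over the matrix units of $B(\V)$. For $j\ge1$ expand
$Y=\sum_i(Y^i)^{[-j]}\In(B_i)$, with $B_i$ supported in $(-j,0]$ and $\|B_i\|\le\|Y\|$.
Apply \eqref{Reset} to each $Y^i$ on the interval $(-j-2\ell,-j]$, and let $\Pi_j$ be
the copy of $\Pi$ there. We obtain a local $A_j$ with
$\|(Y-\In(A_j))\In(\Pi_j)\|\le C\varepsilon_\ell$, where $C$ depends on neither $j$ nor
$\ell$. Since $\Pi_j$ is a projection,
\[
\|(Y-\In(A_j))\In(\Pi_j)\|_2\le C\varepsilon_\ell\,\omega(\Pi)^{1/2} .
\]

The algebra $\In(\fM)$ is invariant under the modular group. By Takesaki's theorem
\cite{Ta1972}, the orthogonal projection $\In\In^*$ restricts to a conditional
expectation $\mathbb{E}$ onto $\In(\fM)$. Put $\varrho=Y-\mathbb{E}(Y)$, and define
$Z\in\fM$ by $\In(Z)=\mathbb{E}(\varrho^*\varrho)$. Applying $1-\mathbb{E}$ to the
vector in the last display yields
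\[
\omega(\Pi_jZ\Pi_j)=\|\varrho\,\In(\Pi_j)\|_2^2\le C\varepsilon_\ell^2\,\omega(\Pi) .
\]
Right multiplication by $\Pi_j$ is bounded uniformly in $j$. Approximating $Z$ by
local operators and using {\bf G2}, we see that the left side tends to
$\omega(Z)\omega(\Pi)$ as $j\to\infty$. Since $\omega(\Pi)>0$, we get
$\|\varrho\|_2^2=\omega(Z)\le C\varepsilon_\ell^2$ for all $\ell$. Thus $\varrho=0$.

To obtain the rate, set $a_d=\max_i\|Y^i-\In(Y^i_d)\|_2$. By \eqref{BestApprox},
$a_d\to0$. For a matrix unit $Y$, expand $Y-\In(Y_d)=\sum_i(Y^i)^{[-d]}\In(B_i)$ with
$B_i$ supported in $(-d,0]$. Lemma~\ref{Cut}(a) gives $\|B_i\|_2\le Ca_d$. Now replace
$(Y^i)^{[-d]}$ by $\In(\tau^{-d}Y^i_{d'})$. In frame $-d-d'$, each resulting error term
is a product of two operators on opposite sides of the bond $(-d,-d+1)$. So
Lemma~\ref{Cut}(a) and \eqref{BestApprox} give $a_{d+d'}\le Ca_da_{d'}$, and $a_d$
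decays exponentially.

Finally, $\fB$ is generated by $\In(\fA)$ and the operators $Y^{[x]}=\sigma^x(Y)$, all
of which lie in $\In(\fM)$. Hence $\In$ is unitary and conjugates $\tau$ to $\sigma$.
The weak convergence follows from {\bf G2}.
\end{proof}

\subsection{Mobile Densities}

The two restrictions of the impurity {\bf I1} to $\V_\pm$ give states $\omega_\pm$,
embeddings $\In_\pm,\Out_\pm$ and contractions $\mathcal{T}_\pm$. All of them depend on
$\varphi$. The key step is that time-invariant vectors cannot tell these two
impurities apart.

\begin{lemma} \label{Transparent}
For all but finitely many $\varphi$ in a neighborhood of $\pi/2$, we have
$\mathcal{T}_+F=\mathcal{T}_-F$ for every time-invariant vector $F$.
\end{lemma}

\begin{proof}
Take one of the two families {\bf I2}, and let $f=\partial_\varphi h$, placed on the
bond $(0,1)$. Differentiating \eqref{Move} in $\varphi$ gives
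\[
\sigma^x(f)-\sigma^{x-1}(f)=\big[q_x,H^{(0)}\big],\qquad
q_x=\big((\partial_\varphi L_x)L_x^*\big)^{[x]} .
\]
The right side is the time derivative of a local operator. If $F$ and $F'$ are
time-invariant vectors, then so are $\In F$ and $\Out F'$. It follows that
$\langle\Out F',\sigma^x(f)\,\In F\rangle$ does not depend on $x$.

On the other hand, for any absorbing impurity and any vectors $F,F'$,
\begin{equation} \label{FarForce}
\lim_{x\to\infty}\langle\Out F',\sigma^x(f)\,\In F\rangle
=\omega(f)\langle F',\mathcal{T}F\rangle .
\end{equation}
Indeed, it is enough to consider local $F$ and $F'$. Then $\sigma^x(f)$ commutes with
$\Out(F')^*$ for large $x$, and Lemma~\ref{Complete} applies.

For invariant $F,F'$ and $p\ne0$ we conclude that
\begin{equation} \label{Factorize}
\langle\Out F',\sigma^x(f)\,\In F\rangle=\omega(f)\langle\Out F',\In F\rangle
\qquad\text{for every }x .
\end{equation}
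For fixed $x$, both sides are continuous in $p$. This follows from Lemma~\ref{Cut}(c)
for local $F,F'$, and in general because $\In$ and $\Out$ are isometries for every $p$.
So \eqref{Factorize} also holds at $p=0$.

At $p=0$ all the operators involved commute with $\Gamma'$. The state is
$\pi_+\omega_++\pi_-\omega_-$, with $\pi_\pm>0$ and $\pi_++\pi_-=1$. Put
\[
z_\pm=\langle F',\mathcal{T}_\pm F\rangle,\qquad
w_\pm=\omega_\pm(f)=\omega_\pm(\partial_\varphi h_\varphi)\pm E_j'(\varphi) .
\]
Let $x\to\infty$ in \eqref{Factorize} and use \eqref{FarForce} in each block. This gives
$\sum_\pm\pi_\pm w_\pm z_\pm=(\sum_\pm\pi_\pm w_\pm)(\sum_\pm\pi_\pm z_\pm)$, that is,
\[
\pi_+\pi_-(w_+-w_-)(z_+-z_-)=0 .
\]
The values of $w_+-w_-$ for $j=1$ and $j=2$ differ by $2(E_1-E_2)'(\varphi)$. This
analytic function has finitely many zeros near $\pi/2$. Away from them, one of the two
families gives $z_+=z_-$. Since $\mathcal{T}_+F-\mathcal{T}_-F$ is itself invariant, we
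may take it as $F'$.
\end{proof}

\begin{thm21}[Mobile Densities]
There exist $\chi_*\ne0$ and $D_d\in\mathcal{D}$ with $\chi(D_d)\to\chi_*$ and
$\sup_RR^{-1/2}\|PD_d(R)\|_2\to0$.
\end{thm21}

\begin{proof}
Take $\varphi$ as in Lemma~\ref{Transparent}, and define vectors of the pure chain by
\[
j_\pm=\In_\pm^*s,\qquad j=j_--j_+ .
\]
Let $F$ be time-invariant. Pairing \eqref{SpinBalance} with $\In_\pm F$ gives
\[
\langle S_x,F\rangle-\langle S_x,\mathcal{T}_\pm F\rangle
=\langle\tau^xj_\pm-\tau^{x-1}j_\pm,F\rangle .
\]
The left side is the same for both signs. So $\langle\tau^xj,F\rangle$ does not depend on
$x$. It tends to zero as $x\to\infty$, because $\omega_\pm(s)=0$. Hence
\begin{equation} \label{NoFrozenPart}
P\tau^xj=0\qquad\text{for all }x .
\end{equation}

Let $s^\pm_d$ be the approximations of $s$ given by Lemma~\ref{Complete}, and put
$D_d=s_d^--s_d^+\in\mathcal{D}$. Then $j-D_d=\sum_{k\ge d}B_k$ with $B_k=D_{k+1}-D_k$.
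The operator $B_k$ has mean zero and is supported in $[-k,0]$. It satisfies
$\|B_k\|\le C$ and $\|B_k\|_2\le Ce^{-\lambda k}$. Use the Cauchy--Schwarz inequality for
$|x|\le2k$ and {\bf G2} for $|x|>2k$ to get
\[
\sum_x|\langle\tau^xB_k,B_k\rangle|+\sum_x|\langle\tau^xB_k,S_0\rangle|\le Ce^{-\lambda k} .
\]
Together with \eqref{NoFrozenPart}, this yields
\[
\|PD_d(R)\|_2\le\sum_{k\ge d}\|B_k(R)\|_2\le Ce^{-\lambda d}\sqrt R ,\qquad
\chi(D_d)\to\chi_*:=\sum_y\langle j,S_y\rangle .
\]

It remains to arrange that $\chi_*\ne0$. In frame $0$ we have $\In(S_y)=S_y$ for $y\ge1$
and $\Out(S_y)=S_y$ for $y\le0$. Sum \eqref{SpinBalance} over $-R<y\le0$, and note that
$\omega_\pm(s\,s^{[-R]})\to0$ by Lemma~\ref{Complete}. We obtain
\[
\sum_y\langle j_\pm,S_y\rangle=\omega_\pm(s^2)+\sum_y\omega_\pm(sS_y)=:\chi_\pm(\varphi) .
\]
By Lemma~\ref{Cut}(c), the middle expression is real-analytic on $[0,\pi)$. At
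$\varphi=0$ the second factor of the impurity is decoupled, and the rest of the system
is the same in both blocks. The decoupled factor has spin $\frac12$ in one block and
spin $0$ in the other, so $\chi_-(0)-\chi_+(0)=\frac14$. Therefore
$\chi_*=\chi_-(\varphi)-\chi_+(\varphi)$ vanishes for at most finitely many $\varphi$ near
$\pi/2$, and we choose $\varphi$ to avoid them.
\end{proof}

\subsection{Trapping}

We now use the impurities {\bf I3}, with states $\omega_n$. Let $P_n$ be the projection
onto their time-invariant vectors, and let $d\nu$ be the uniform probability measure on
the unit sphere. By {\bf I3}, for neutral local $A$ and in operator norm,
\begin{equation} \label{Classical}
\|\hat\nu^{[x]}-\hat\nu^{[x-1]}\|\le C/n,\qquad
\In(A)=\sum_iq_i(\hat\nu)\,\Out(A_i)+O(1/n) .
\end{equation}
In particular, $\hat\nu$ commutes with $\Out(B)$ up to $O(1/n)$ when $B$ is local.
Moreover, for every polynomial $q$,
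\begin{equation} \label{Independent}
\lim_{n\to\infty}\omega_n\big(q(\hat\nu)\,\Out(B)\big)=\omega(B)\int q\,d\nu .
\end{equation}
To see this, replace $\hat\nu$ by $\hat\nu^{[x]}$ at a cost $O(x/n)$. In frame $x$,
Lemma~\ref{Cut}(b) factorizes the expectation up to $O(e^{-\lambda x})$. By $SU(2)$
invariance, $\omega_n(q(\hat\nu))$ is the normalized trace of $q(\hat\nu)$, which tends
to $\int q\,d\nu$. Now let $n\to\infty$ and then $x\to\infty$.

\begin{lemma} \label{FrozenAxis}
Suppose that $\fM$ contains a nonzero time-invariant spin vector. Then
$\|(1-P_n)\hat\nu^3\|_2\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $(F^1,F^2,F^3)$ be the spin vector. After taking real or imaginary parts and
rescaling, we may assume that it is self-adjoint with $\omega(F^aF^b)=\delta_{ab}$. Put
\[
Z(F)=\Out(\tau F^1)\In(F^2)-\Out(\tau F^2)\In(F^1),\qquad
Z_K(F)=\frac1K\sum_{x=1}^K\sigma^xZ(F) .
\]
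These operators are time-invariant.

Fix a small $\delta>0$. By Kaplansky's density theorem and averaging over
$SU(2)\times U(1)$, there is a local self-adjoint spin vector $A$ with $\|A^a\|\le C$ and
$\|A^a-F^a\|_2\le\delta$. The operators $\In(F^a)$ are neutral and time-invariant, so
they are fixed by the modular group. It follows that
$\|Z_K(F)-Z_K(A)\|_2\le C\delta$, uniformly in $n$ and $K$.

Let $B_\nu=\tau\big(A^1\rho_\nu(A^2)-A^2\rho_\nu(A^1)\big)$. Since $\rho_\nu$ rotates by
$\pi/2$, we have $\omega(B_\nu)=\kappa\nu^3$ with $|\kappa|=2\|A^3\|_2^2\ge1$. By
\eqref{Classical} and \eqref{Independent},
\[
\lim_{n\to\infty}\|Z_K(A)-\kappa\hat\nu^3\|_2^2
=\int\Big\|\frac1K\sum_{x=1}^K\tau^xB_\nu-\omega(B_\nu)\Big\|_2^2\,d\nu .
\]
By {\bf G2} the right side tends to zero as $K\to\infty$. Hence
$\limsup_n\|(1-P_n)\hat\nu^3\|_2\le C\delta$, and $\delta$ is arbitrary.
\end{proof}

\begin{thm22}[Trapping]
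If $\fM$ contains a nonzero time-invariant spin vector, then
$|\chi(D)|\le C\sup_RR^{-1/2}\|PD(R)\|_2$ for all $D\in\mathcal{D}$.
\end{thm22}

\begin{proof}
Denote the supremum by $\delta$. Constants written $C_D$ may depend on $D$, and constants
written $C$ do not. Fix $0<\varepsilon<1$ and let $R=\lfloor\varepsilon n^2\rfloor$. Write
$S(R)=S_1+\cdots+S_R$. By \eqref{SpinBalance},
\[
\Delta:=\In(S(R))-\Out(S(R))=s^{[R]}-s .
\]
We estimate $\langle\In(D(R)),\Delta\rangle$ in two ways.

The first expression for $\Delta$ and {\bf G2} give $\|\Delta\|_2\le C\sqrt R$. Since
$s=\frac n2\hat\nu^3+O(1)$, the second expression and Lemma~\ref{FrozenAxis} give
$\|(1-P_n)\Delta\|_2=o(n)=o(\sqrt R)$. Also $P_n\In=\In P$ and $\|D(R)\|_2\le C_D\sqrt R$.
Therefore
\begin{equation} \label{Upper}
\limsup_{n\to\infty}\frac1R\,|\langle\In(D(R)),\Delta\rangle|\le C\delta .
\end{equation}

Next we compute the same quantity directly. The incoming part is
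$R^{-1}\langle D(R),S(R)\rangle$, which tends to $\chi(D)$. The outgoing part is
\[
\frac1R\sum_{x,y=1}^R\langle\In(\tau^yD),\Out(S_x)\rangle .
\]
Fix a large integer $K$ and split the sum over $y$ into three ranges.

If $|y-x|<K$, the summand depends only on $y-x$ and $n$. By \eqref{Classical} and
\eqref{Independent} it converges to
\[
\int\langle\rho_\nu(\tau^{y+1}D),S_x\rangle\,d\nu=\tfrac13\langle\tau^{y+1}D,S_x\rangle .
\]
The factor $\frac13$ is the average of a rotation by $\pi/2$ over its axis.

If $y\ge x+K$, then in frame $x$ the two operators are simply $\tau^yD$ and $S_x$. By
Lemma~\ref{Cut}(b), these terms contribute at most $C_De^{-\lambda K}$ for each $x$.

For $y\le x-K$, put $X_d=\sum_{1\le y\le x-d}\In(\tau^yD)$, so that
$\|X_d\|_2\le C_D\sqrt R$. Inverting the rotation in \eqref{Classical} gives quadratic
polynomials $M^a$ such that
\[
\Out(S_x)=\sum_aM^a_K\,\In(S^a_{x-1})+O(K/n),\qquad M_d^a:=M^a(\hat\nu^{[x-d]}) .
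\]
The error term contributes at most $C_DK\sqrt R/n\le C_DK\sqrt\varepsilon$ to
$\langle X_K,\Out(S_x)\rangle$. For the main term, use the finite telescoping sum
\[
(M_K^a)^*X_K=\sum_{d\ge K}W_d^a,\qquad W_d^a=(M^a_d)^*X_d-(M^a_{d+1})^*X_{d+1} .
\]
By \eqref{Classical}, $\|W_d^a\|_2\le C_D(1+\sqrt R/n)\le C_D$. In frame $x-d$, the
operator $W_d^a$ acts on the impurity and on sites to its left, while $\In(S^a_{x-1})$ is
the spin at site $x-1$ and has mean zero. So Lemma~\ref{Cut}(b) gives
$|\langle W_d^a,\In(S^a_{x-1})\rangle|\le C_De^{-\lambda d}$. This range therefore
contributes at most $C_D(K\sqrt\varepsilon+e^{-\lambda K})$ for each $x$.

Adding the three ranges, we find
\[
\limsup_{n\to\infty}\Big|\frac1R\langle\In(D(R)),\Delta\rangle-\frac23\chi(D)\Big|
\le C_D\big(K\sqrt\varepsilon+e^{-\lambda K}\big) .
\]
Compare this with \eqref{Upper}, let $\varepsilon\to0$, and then let $K\to\infty$. We
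obtain $\frac23|\chi(D)|\le C\delta$.
\end{proof}

\subsection{Decay of Correlations} \label{DecayProof}

We return to the full fermion algebra, on whose odd part $\omega$ vanishes.

\begin{thm23}[Decay of Correlations]
If $A\in\fA$ has zero average over spin rotations, then its spectral measure has no atoms
and \eqref{MeanSquare} holds. For $\mu=0$ the same is true with pseudospin in place of spin.
\end{thm23}

\begin{proof}
By density and linearity, we may assume that $A$ belongs to an irreducible multiplet
$(A_i)$ of local operators, with nonzero spin and definite gauge charge. Suppose that its
spectral measure has an atom at $E$. By the mean ergodic theorem, and because the GNS
vector is separating, the limits
\[
F_i=\lim_{T\to\infty}\frac1T\int_0^Te^{-iEt}\alpha_t(A_i)\,dt
\]
exist strongly in $\fM$. They form a nonzero multiplet of the same type. Each $F_i$ is an
eigenoperator of the time evolution and of the gauge group, and hence of the modular
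group. So right multiplication by $F_i$ is bounded for $\|\cdot\|_2$.

The operators $Z_{ij}=F_i^*\,\tau^x(F_j)$ are neutral and time-invariant. We claim that
\[
\lim_{x\to\infty}\langle Z_{ij},Z_{kl}\rangle=\omega(F_iF_k^*)\,\omega(F_j^*F_l) .
\]
Approximate the $F_i$ in the strong-$*$ topology by uniformly bounded local operators of
the same charge. This approximates $Z_{ij}$ in $\|\cdot\|_2$, uniformly in $x$. For local
operators the claim is {\bf G2}, applied to the even operators $F_iF_k^*$ and $F_j^*F_l$.

By Schur's lemma the limit is a positive multiple of $\delta_{ik}\delta_{jl}$. For large $x$
the $Z_{ij}$ are thus linearly independent. They span the tensor product of a nontrivial
irreducible representation of $SU(2)$ with its dual, which contains spin one. So $\fM$
contains a nonzero time-invariant spin vector. Applying Theorem~\ref{Trapping} to the
densities $D_d$ of Theorem~\ref{Mobile} gives $\chi_*=0$, a contradiction.

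Hence there are no atoms, and \eqref{MeanSquare} follows from Wiener's theorem. For $\mu=0$,
the substitution $c_{x\downarrow}\mapsto(-1)^xc_{x\downarrow}^*$ turns the pseudospin
statement at coupling $U$ into the spin statement at coupling $-U$.
\end{proof}


\section{Validation} \label{Validation}

This section compares the argument with cases that can be computed by hand. The proofs do
not depend on it.

\paragraph{Free and Atomic Limits}

At $U=0$ one has
\[
\omega\big(c_{0\varsigma}^*\alpha_t(c_{0\varsigma})\big)
=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{e^{2it\cos k}}{1+e^{-2\beta\cos k-\mu}}\,dk ,
\]
which tends to zero. Wick's theorem then extends Theorem~\ref{Decay} to $U=0$. If instead
the hopping is removed, every $S_x$ is conserved and the theorem fails. So translation
invariance and $SU(2)$ symmetry alone cannot imply the result.

\paragraph{Electron Dispersion}

The Appendix gives $2E_j=g\pm2\sqrt{1-g^2\cot^2\varphi}$, with an explicit function $g$ of
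$\varphi$. If we set $\sin k=g\cot\varphi$, the term $E_j\Gamma'$ splits the two blocks by
$g-2\cos k$. The two families {\bf I2} correspond to $k$ and $\pi-k$. The construction thus
reproduces the rapidity $\sin k$ and the energy $-2\cos k$ of an electron in the Lieb--Wu
solution \cite{LiWu1968}, although neither was an input.


\section{Conclusion}

At positive temperature and zero field, the Hubbard chain has no eigenoperator that carries
spin. At half filling it has none that carries pseudospin. Apart from general facts on
one-dimensional Gibbs states, the proof uses three properties of the model:
\begin{enumerate}
\item it has a family of absorbing impurities that degenerates into two impurities with
different spin content;
\item the energy splitting between these two impurities varies along the family; and
\item it has impurities of large spin that act on local observables as rotations.
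\end{enumerate}
The third property detects an invariant operator through the way it rotates, so it gives no
information on singlets. Whether the Hubbard chain has nontrivial invariant singlets
remains open.


\section{Appendix}

\subsection{A Criterion for Movable Impurities}

Introduce Majorana operators by $i^xc_{x\uparrow}=\frac12(\gamma_x^1+i\gamma_x^2)$ and
$i^xc_{x\downarrow}=\frac12(\gamma_x^3+i\gamma_x^4)$. They are self-adjoint, anticommute and
square to one. Their shift differs from $\tau$ by a gauge transformation, which we absorb in
$\tau$. For any quadruple $\gamma$ of this kind, write
$\Gamma_\gamma=-\gamma^1\gamma^2\gamma^3\gamma^4$ for its parity,
$\Pi_\gamma=(1-\Gamma_\gamma)/2$ for the projection onto single occupancy, and $S_\gamma$,
$\eta_\gamma$ for its spin and pseudospin. With $u=U/2$,
\[
2H=\sum_x\big(i\gamma_x\cdot\gamma_{x+1}+u\Gamma_{\gamma_x}\big) .
\]

We work with fermions. To pass to the spin chain in frame $x$, order the impurity between
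sites $x$ and $x+1$ in the Jordan--Wigner transformation. This multiplies $L$ by the sign for
exchanging the impurity with a site. That sign is $SU(2)\times U(1)$-invariant, and identities
between even operators carry over unchanged.

The impurity consists of a quadruple $\xi$ and an additional algebra $\mathcal{C}$, whose odd
elements anticommute with $\xi$. Given $c\in\mathbb{R}$, define $m\in(-1,1)$, $r>0$ and $g$ by
\[
c=\frac{um}{1-m^2},\qquad r=\sqrt{1-m^2},\qquad g=u\,\frac{1+m^2}{1-m^2} .
\]
These are real-analytic functions of $c$. Let $J^{ab}=-J^{ba}$ be even self-adjoint elements
of $\mathcal{C}$, and put
\[
\Lambda^a=\sum_bJ^{ab}\xi^b,\qquad \Xi=i\Gamma_\xi\xi+\Lambda .
\]
Let $\mathsf{B}$ be the exponential of a multiple of $\xi\cdot\gamma$ for which
\[
\mathsf{B}\xi\mathsf{B}^*=\tilde\xi:=m\xi+r\gamma,\qquad
\mathsf{B}\gamma\mathsf{B}^*=\tilde\gamma:=m\gamma-r\xi .
\]

\begin{lemma} \label{Criterion}
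Let $b',b''$ be quadruples of odd self-adjoint elements of $\mathcal{C}$, and let
$Q_0\in\mathcal{C}$ be even and self-adjoint. Suppose that an even unitary $W$ on the impurity
satisfies
\begin{gather}
\xi':=W\xi W^*=\cos\varphi\,\xi+b'+c\,\Xi,\qquad
\xi'':=W^*\xi W=\cos\varphi\,\xi+b''-c\,\Xi, \label{W1}\\
W^*\big(g\Gamma_\xi-ib''\cdot\xi+Q_0\big)W=g\Gamma_\xi+ib'\cdot\xi+Q_0 . \label{W2}
\end{gather}
Then \eqref{Move} holds with $L=W\mathsf{B}$ and, on the bond $(x,x+1)$,
\begin{gather*}
2h=i\gamma_x\cdot(r\xi+m\gamma_{x+1})-ir\,\xi'\cdot\gamma_{x+1}+Q,\\
Q=(g-4cm)\Gamma_\xi+icm\,\Lambda\cdot\xi+i(mb'-b'')\cdot\xi+Q_0 .
\end{gather*}
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_x$. We have
\begin{equation} \label{LAction}
L(r\xi+m\gamma)L^*=\gamma,\qquad L\gamma L^*=m\gamma-r\xi' .
\end{equation}
These identities match the terms of \eqref{Move} that contain $\gamma_{x-1}$ or $\gamma_{x+1}$.
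What remains to be shown is
\begin{equation} \label{Remaining}
\mathsf{B}\big(-ir\,\xi'\cdot\gamma+Q+u\Gamma_\gamma\big)\mathsf{B}^*
=u\Gamma_\gamma+ir\,\gamma\cdot\xi''+W^*QW .
\end{equation}

By \eqref{W1}, the identity $W^*(i\xi'\cdot\xi)W=i\xi\cdot\xi''$ reads
\[
W^*\big(ib'\cdot\xi-4c\Gamma_\xi+ic\Lambda\cdot\xi\big)W
=-ib''\cdot\xi-4c\Gamma_\xi+ic\Lambda\cdot\xi .
\]
Multiplying by $m$ and adding \eqref{W2} gives
\[
W^*QW=(g-4cm)\Gamma_\xi+icm\,\Lambda\cdot\xi+i(b'-mb'')\cdot\xi+Q_0 .
\]

Now compare the two sides of \eqref{Remaining} by degree in $(\xi,\gamma)$. The terms with
$\cos\varphi$ agree because $\tilde\xi\cdot\tilde\gamma=\xi\cdot\gamma$. The linear terms agree
because
\[
-rb'\cdot\tilde\gamma+(mb'-b'')\cdot\tilde\xi=-rb''\cdot\gamma+(b'-mb'')\cdot\xi .
\]

The other terms come from the quadratic form $y\mapsto\sum J^{ab}y^by^a$ and the quartic form
$y\mapsto\Gamma_y$ on the plane spanned by $\xi$ and $\gamma$. Under polarization,
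$\Lambda\cdot\xi$ and $\Lambda\cdot\gamma=-\gamma\cdot\Lambda$ correspond to the commuting
monomials $\xi^2$ and $\xi\gamma$. Likewise $\Gamma_\xi$ and $\Gamma_\xi\,\xi\cdot\gamma$
correspond to $\xi^4$ and $4\xi^3\gamma$. So it suffices to check two identities between
ordinary polynomials:
\begin{gather*}
m\tilde\xi^2-r\tilde\xi\tilde\gamma=m\xi^2+r\xi\gamma,\\
4rc\,\tilde\xi^3\tilde\gamma+(g-4cm)\tilde\xi^4+u\tilde\gamma^4
=u\gamma^4-4rc\,\xi^3\gamma+(g-4cm)\xi^4 .
\end{gather*}
Both sides of the first equal $\xi\tilde\xi$. For the second, substitute
$r\gamma=\tilde\xi-m\xi$ and $r\tilde\gamma=m\tilde\xi-\xi$. It becomes
\[
u(\gamma^4-\tilde\gamma^4)=g(\tilde\xi^4-\xi^4)-4c(\tilde\xi^3\xi-\tilde\xi\xi^3),
\]
which follows from the binomial theorem.
\end{proof}

All the operators $W$ below are invariant under $SU(2)\times U(1)$, and so are the resulting
$L$ and $h$.

\subsection{The Three Families}

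\paragraph{Large Spin}

Let $\mathcal{C}=B(\C^n)$, with all elements even, and put
$T=2n\,S_\xi\cdot\hat\nu+\Pi_\xi$. Addition of angular momenta gives $T^2=n^2\Pi_\xi$. The
quadruple $\Xi=-i[T,\xi]$ has the required form, because $-i[\Pi_\xi,\xi]=i\Gamma_\xi\xi$ and
$S_\xi$ is quadratic in $\xi$. Set
\[
W=e^{-i\varphi T/n}=1-\Pi_\xi+\cos\varphi\,\Pi_\xi-i\sin\varphi\,T/n .
\]
Since $\xi$ exchanges $\Pi_\xi$ and $1-\Pi_\xi$, equation \eqref{W1} holds with $b'=b''=0$ and
$c=n^{-1}\sin\varphi$. Equation \eqref{W2} holds with $Q_0=0$, because $W$ commutes with
$\Gamma_\xi$.

Take $\varphi=\pi/4$. Then $m=O(1/n)$ and $c\Lambda=O(1)$, so $h$ is bounded. Conservation of
spin gives $\|[L,\hat\nu^a]\|\le C/n$. Up to $O(1/n)$, the unitary $\mathsf{B}$ sends $\xi$ to
$\gamma$ and $\gamma$ to $-\xi$, and $W$ is the spin rotation of $\xi$ by $\pi/2$ about
$\hat\nu$. Hence conjugation by $L_{b+1}\cdots L_a$ sends $\gamma_x$, for $a\le x\le b$, to
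$-\rho_{\hat\nu}(\gamma_{x+1})+O(1/n)$. The signs cancel in even operators, which proves {\bf I3}.

\paragraph{Two Sites}

Let $\mathcal{C}$ be generated by a second quadruple $\zeta$, so that $\Gamma'=\Gamma_\zeta$. Put
\[
Y=\tfrac i2\,\zeta\cdot\xi,\qquad Z=\Gamma_\zeta|Y|,\qquad
T=4(S_\xi\cdot S_\zeta-\eta_\xi\cdot\eta_\zeta)+\Pi_\xi+\Pi_\zeta-1 .
\]
As before, $\Xi=-i[T,\xi]$ has the required form.

The operator $Y$ commutes with spin and pseudospin and anticommutes with $\Gamma_\zeta$. Its
eigenvalues $0$, $\pm1$, $\pm2$ have multiplicities $6$, $4$, $1$. The decomposition of
$\C^4\otimes\C^4$ is therefore as follows.
\[
\begin{array}{c|cccccc}
(\text{spin},\text{pseudospin})&(1,0)&(0,1)&(\frac12,\frac12)&(\frac12,\frac12)&(0,0)&(0,0)\\ \hline
(\Gamma_\xi,\Gamma_\zeta)&(-,-)&(+,+)&(+,-)&(-,+)&(-,-)&(+,+)\\
|Y|&0&0&1&1&2&2\\
T&2&-2&0&0&-2&2
\end{array}
\]
The table shows that $Z=\frac12T+\Gamma_\zeta$. Hence
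\[
-i[Y,\xi]=\zeta,\qquad -i[2Z,\xi]=\Xi .
\]
Where $|Y|\ne0$, the operators $\sigma_2=Y/|Y|$, $\sigma_3=\Gamma_\zeta$ and
$\sigma_1=i\sigma_3\sigma_2$ are Pauli matrices that commute with $|Y|$.

Given $0<\varphi<\pi$ and $|p|<\sin\varphi$, define
\[
2c=\sqrt{\sin^2\varphi-p^2},\qquad
\kappa=\frac{p\sigma_2+2c\sigma_3}{\sin\varphi},\qquad
M=\kappa|Y|=\frac{pY+2cZ}{\sin\varphi} .
\]
We claim that $[M,[M,\xi]]=\xi$. Since $[Y,[Y,\xi]]=\xi$, the operator $\xi$ changes $Y$ by
$\pm1$. Let $\xi_{10}$ be its component from $|Y|=0$ to $|Y|=1$, and $\xi_{21}$ its component
from $|Y|=1$ to $|Y|=2$. Then $[M,\xi_{10}]=\kappa\xi_{10}$. The component $\xi_{21}$ commutes
with $\sigma_2$ and $\sigma_3$, so $[M,\xi_{21}]=\kappa\xi_{21}$. Since $\kappa^2=1$, the claim
holds for these components and their adjoints, whose sum is $\xi$.

It follows that $W_0=e^{-i\varphi M}$ satisfies
\[
W_0\xi W_0^*=\cos\varphi\,\xi+p\zeta+c\,\Xi,\qquad
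W_0^*\xi W_0=\cos\varphi\,\xi-p\zeta-c\,\Xi .
\]

For {\bf I1}, take $p=0$, $W=e^{-i\varphi Z}$ and $Q_0=0$. This $W$ commutes with $\Gamma_\xi$
and $\Gamma_\zeta$, so Lemma~\ref{Criterion} applies. The formulas extend analytically to
$\varphi=0$. There $c=m=0$ and $W=1$, so $h_0$ does not involve $\zeta$.

For {\bf I2}, put $\zeta_\psi=e^{i\psi\Gamma_\zeta}\zeta$ and take
\[
W=e^{i\psi\Gamma_\zeta/4}\,W_0\,e^{i\psi\Gamma_\zeta/4},\qquad Q_0=2E\,\Gamma_\zeta ,
\]
with real $\psi$ and $E$ to be determined. Then \eqref{W1} holds with $b'=p\zeta_{\psi/2}$ and
$b''=-p\zeta_{-\psi/2}$. Condition \eqref{W2} becomes
\[
N_-W_0=W_0N_+,\qquad N_\pm=g\Gamma_\xi+2E\Gamma_\zeta+ip\,\zeta_{\pm\psi}\cdot\xi .
\]
This is automatic where $|Y|=0$. Where $|Y|=\ell\in\{1,2\}$, we have
\begin{gather*}
W_0=\cos\ell\varphi-i\kappa\sin\ell\varphi,\\
N_\pm=\big(2E+(-1)^\ell g\big)\sigma_3+2p\ell(\cos\psi\,\sigma_2\pm\sin\psi\,\sigma_1) .
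\end{gather*}
Multiplying out gives
\[
N_-W_0-W_0N_+=2p\Big[\frac{\sin\ell\varphi}{\sin\varphi}
\big(4c\ell\cos\psi-2E-(-1)^\ell g\big)-2\ell\sin\psi\cos\ell\varphi\Big]\sigma_1 .
\]
The bracket vanishes for both values of $\ell$ provided that
\begin{equation} \label{Parameters}
2E=g+4c\cos\psi-2\cos\varphi\sin\psi,\qquad
\cos\varphi\,(g-2c\cos\psi)=\sin^2\varphi\,\sin\psi .
\end{equation}
At $(\varphi,p)=(\pi/2,0)$ the second equation has the simple roots $\psi=0$ and $\psi=\pi$. The
implicit function theorem gives two real-analytic families.

At $p=0$, the unitary $W$ is $e^{-i\varphi Z}$ times a function of $\Gamma_\zeta$, and
$h=h_\varphi+E\Gamma_\zeta$. Equations \eqref{Parameters} reduce to
$\cos(\psi-\varphi)=g\cot\varphi$ and $2E=g-2\sin(\psi-\varphi)$. Thus
\[
2E_{1,2}=g\pm2\sqrt{1-g^2\cot^2\varphi} .
\]
Since $g\ne0$, the difference $E_1-E_2$ is not constant.

\paragraph{Absorption}

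It remains to prove the absorption statements in {\bf I1} and {\bf I2}. By {\em weight} we mean
the third component of the pseudospin for the block $\V_+$, and the third component of the spin
in the other cases. Let $e$ and $e_*$ be the vectors of highest weight of a site and of the
impurity. Each is unique up to a phase. Since $L$ conserves weight, $e_*\otimes e$ is an
eigenvector of $L$.

The contraction $\mathsf{A}=\langle e|L|e\rangle$ on the impurity preserves weight. The operators
$\langle e'|L|e\rangle$, where $e'$ runs over the other basis vectors of a site, strictly raise it.
The vector $L_\ell\cdots L_1(w\otimes e^{\otimes\ell})$ therefore has only polynomially many nonzero
components in the site basis, each containing a bounded number of raising factors. So absorption
holds if $\mathsf{A}$ has spectral radius less than one on $e_*^\perp$. The same condition gives
absorption for the adjoint, since $\langle e|L^*|e\rangle=\mathsf{A}^*$.

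Suppose then that $w$ is an eigenvector of $\mathsf{A}$, of definite parity, with an eigenvalue of
modulus one. Then $w\otimes e$ is an eigenvector of $L$. Consider the vectors $z\in\C^4$ for which
$z\cdot\gamma$ raises the weight by $\frac12$. The common kernel of these operators is $\C e$. By
\eqref{LAction},
\[
(z\cdot\xi)w=0,\qquad(z\cdot\xi')w=0 .
\]
The first equation gives $w=e\otimes w'$. The second then reduces to
$(z\cdot b')w+c(z\cdot\Lambda)w=0$. The two terms have opposite parity $\Gamma_\xi$, so both vanish.

If $p\ne0$, we get $(z\cdot\zeta)w'=0$ for all such $z$, so $w'$ is a multiple of $e$. On the block
$\V_-$, the vector $(z\cdot\Lambda)w$ is a nonzero multiple of
$(z\cdot\xi)S_\xi^-e\otimes S_\zeta^+w'$. Since $c\ne0$, we get $S_\zeta^+w'=0$. On $\V_+$ the same
argument applies with the pseudospin. In each case $w$ is a multiple of $e_*$. This completes the
proof of Proposition~\ref{Families}. \qed


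\end{document}
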